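\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\inte}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}

\title[Partially hyperbolic H\'enon maps]
{A short proof of the structure theorem for partially hyperbolic H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Lyubich and Peters proved that a substantially dissipative complex H\'enon map with a dominated splitting on its Julia set has finitely many Fatou components, all of them attracting or parabolic basins, and satisfies $J=J^*$. We give a short proof that applies to all dissipative maps. Its core is a Schwarz lemma in one variable, which replaces the extension of the stable lamination, the uniformization of wandering components and the induction on degrees.
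\end{abstract}

\maketitle

\section{Introduction}

A complex H\'enon map is a finite composition of automorphisms of $\C^2$ of the form
$$
(x,y)\mapsto (p(x)-by,\,x),\qquad \deg p\ge 2,\quad b\neq 0 .
$$
Such a map $f$ has constant Jacobian. It is called \emph{dissipative} if $|\Jac f|<1$, and \emph{substantially dissipative} if $|\Jac f|<(\deg f)^{-2}$.

A polynomial in one variable has no wandering Fatou components \cite{Su}, and its repelling cycles are dense in the Julia set. For H\'enon maps the first statement can fail \cite{BB}. The analogue of the second, that the Julia set $J$ equals the closure $J^*$ of the saddle points, is a long-standing question. Bedford and Smillie \cite{BS1} proved both statements for hyperbolic maps. A wider class consists of the maps with a dominated splitting over $J$. They play the part of polynomials with no critical point on the Julia set, and need not be hyperbolic \cite{RT}. The following theorem was proved by Lyubich and Peters \cite{LP21} for substantially dissipative maps.

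\begin{thm}\label{main}
Let $f$ be a dissipative H\'enon map with a dominated splitting over $J$. Then:
\begin{itemize}
\item no Fatou component of $f$ is wandering;
\item there are finitely many periodic Fatou components, and each of them is an attracting or a parabolic basin;
\item $J=J^*$.
\end{itemize}
\end{thm}

The proof in \cite{LP21} is modeled on Ma\~n\'e's theorem \cite{M,ST}: the diameters and the degrees of pullbacks of small disks are bounded by a joint induction. To make sense of degrees in two variables, it extends the stable lamination by the $\lambda$-lemma, uniformizes the wandering components, and estimates orders of tangency. Substantial dissipativity enters through Wiman's Theorem, which makes the degrees finite.

We keep two ideas from \cite{LP21}. Pullbacks are taken inside a complex line, and only finitely many wandering components reach outside the region of dominated splitting, so that an orbit meets them a bounded number of times. However, we do not count degrees. We cut the orbit at these few moments and multiply the norms of the derivatives along the pieces. The product $\la$ is at least $\|df^n\|$, and $\log\la$ is harmonic, up to a bounded error, on arbitrarily large hyperbolic disks of the pullback. A Schwarz lemma then shows that the pullback has size at least a constant times $1/\la$. This one estimate excludes wandering components, rotation basins and infinite families of sinks.

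The Schwarz lemma is proved by examining a maximum point, as in Ahlfors' classical argument \cite{A}. The idea of letting the hyperbolic metric absorb a bounded contribution from the critical points was suggested by Ye's recent proof of Sullivan's theorem \cite{Y}. Lemma \ref{reverse} uses Richberg's gluing device \cite{R}. The equality $J=J^*$ is independent of the main estimate. Our argument for it follows the approach of Guerini and Peters \cite{GP} and Dujardin \cite{D}, and uses observations on disks in $K^\pm$ close to those of Bedford and Dujardin \cite{BD}. No result of \cite{LP21} or \cite{Y} is used.

The paper is organized as follows. Section \ref{s:1D} contains the Schwarz lemma, and Section \ref{s:back} recalls the general facts on H\'enon maps that we need. Sections \ref{s:dom} and \ref{s:per} treat dominated splittings and periodic components. The main estimate, Proposition \ref{key}, is proved in Section \ref{s:key}. Theorem \ref{main} is deduced in Section \ref{s:cons}, together with hyperbolicity away from the parabolic cycles.

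\section{The one-dimensional estimate}\label{s:1D}

We write $\D_r=\{|\zeta|<r\}$ and $\D=\D_1$, and we denote by $M_r(u)$ the mean of a function $u$ over the circle $\partial\D_r$.

\begin{prop}\label{schwarz}
For every $A\ge0$ there exist $r\in(0,1)$ and $c>0$ with the following property. Let $B=B(q,\beta)$ be a Euclidean ball in $\C^k$, let $g:\C\to\C^k$ be holomorphic, and let $V$ be a bounded component of $g^{-1}(B)$. Let $\la:\C\to(0,\infty)$ be continuous, with $\log\la$ subharmonic, and suppose that
\begin{enumerate}
\item[(a)] $\|g'\|\le\la$ on $V$;
\item[(b)] $M_r(\log\la\circ\psi)\le\log\la(\psi(0))+A$ for every holomorphic $\psi:\D\to V$.
\end{enumerate}
Then $\dist(t,\partial V)\ge c\beta/\la(t)$ for every $t\in V$ with $g(t)\in B(q,\beta/2)$.
\end{prop}

\begin{proof}
Choose $0<s<r<1$ with $(1-s^2)e^A\le 1/4$. After replacing $g$ by $(g-q)/\beta$ and $\la$ by $\la/\beta$, we may assume that $B$ is the unit ball. By the Maximum Principle $V$ is simply connected. Let $\rho$ be its hyperbolic density, normalized to be $(1-|\zeta|^2)^{-1}$ for $\D$. The Schwarz Lemma and Koebe's Theorem give
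$$
1/4\le \rho(t)\dist(t,\partial V)\le 1 .
$$
The function $1-\|g\|$ is locally Lipschitz on $\C$ and vanishes on $\partial V$. Hence
$$
\Theta=\rho\,(1-\|g\|)^2/\la
$$
tends to $0$ at $\partial V$ and attains its maximum in $V$. Let $\psi:\D\to V$ be a Riemann map sending $0$ to a maximum point, and put
$$
G=g\circ\psi,\qquad w=1-\|G\|,\qquad u=\log\la\circ\psi+\log|\psi'| .
$$
Then $\Theta\circ\psi=w^2e^{-u}/(1-|\zeta|^2)$, so maximality reads
\begin{equation}\label{max}
w(\zeta)^2\le w(0)^2\,(1-|\zeta|^2)\,e^{u(\zeta)-u(0)} .
\end{equation}
The function $u$ is subharmonic and $\log|\psi'|$ is harmonic, so by (b)
$$
M_s(u)\le M_r(u)\le u(0)+A .
$$
Thus $u(\zeta_1)\le u(0)+A$ at some $\zeta_1\in\partial\D_s$. By \eqref{max} and the choice of $s$ we have $w(\zeta_1)\le w(0)/2$, whence
\begin{equation}\label{moves}
\|G(\zeta_1)-G(0)\|\ge w(0)/2 .
\end{equation}

Next we bound $G'$. Let $H=(1+r)/(1-r)$. Since $w$ is the infimum of the positive harmonic functions $1-\re\langle G,e\rangle$ over unit vectors $e$, Harnack's inequality gives $w\ge w(0)/H$ on $\partial\D_r$. By \eqref{max}, the subharmonic function $u-u(0)+2\log H$ is therefore non-negative on $\partial\D_r$. Its mean there is at most $A+2\log H$. Comparing it with its Poisson integral we obtain
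$$
u-u(0)\le\frac{r+s}{r-s}\,(A+2\log H)=:\log C\qquad\text{on }\overline\D_s .
$$
By (a), $\|G'\|\le e^u\le Ce^{u(0)}$ on $\overline\D_s$. Now \eqref{moves} gives $w(0)\le 2Ce^{u(0)}$, so
$$
\max\Theta=w(0)^2e^{-u(0)}\le 2C .
$$
If $\|g(t)\|<1/2$ it follows that $\rho(t)\le 8C\la(t)$, and we can take $c=1/(32C)$.
\end{proof}

As a guide to what follows, consider a polynomial $p$ for which $Q=\{|p'|\le\eta\}$ is disjoint from the Julia set. One takes
$$
g=p^n,\qquad \la=\prod_{j<n}\max\big(|p'\circ p^j|,\eta\big),
$$
and for $B$ a small disk, centered on the Julia set, that avoids the forward orbit of the non-wandering part of $Q$. The $j$-th term of $\log\la\circ\psi$ is harmonic on $\D_r$ unless $p^j\psi(\overline\D_r)$ meets $Q$. For small $B$ this forces $p^j\psi(\overline\D_r)$ into one of finitely many wandering components, each of which occurs for at most one $j$. So (b) holds with a constant $A$ that depends neither on $n$ nor on $r$. We will carry out the same plan for H\'enon maps.

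\section{H\'enon maps: notation and known results}\label{s:back}

Let $f$ be a dissipative H\'enon map of degree $d$. The facts in this paragraph can be found in \cite{FM,BS1}. Let $K^\pm$ be the sets of points with bounded forward, respectively backward, orbit, and put
$$
K=K^+\cap K^-,\qquad J^\pm=\partial K^\pm,\qquad J=J^+\cap J^-,\qquad F=\inte K^+ .
$$
The Green functions $G^\pm\ge0$ are continuous and plurisubharmonic. They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. The function $\max(G^+,G^-)$ is proper, and $G^+=\log|x|+O(1)$ when $|x|$ is large and $|x|\ge|y|$. There are finitely many periodic points of each period. Dissipativity implies that $K^-=J^-$, so that $J=K\cap J^+$ and $K\sm J\subset F$.

It follows that for a holomorphic map $\psi$ with values in $K^+$, the sequence $(f^n\circ\psi)_{n\ge0}$ is locally uniformly bounded. Hence it is equicontinuous on compact sets, and its limit maps take values in $K$. The same holds for $K^-$ and $f^{-1}$.

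\subsection{Fatou components}
By a \emph{Fatou component} we mean a component of $F$; as usual, the escaping set $\C^2\sm K^+$ is left aside. An invariant component $U$ is
\begin{itemize}
\item an \emph{attracting basin} if it is the basin of an attracting fixed point;
\item a \emph{rotation basin} if it is the basin of an invariant Riemann surface $\Sigma$, properly embedded in $U$, on which $f$ is conjugate to an irrational rotation of a disk or an annulus;
\item a \emph{parabolic basin} if $f^n$ converges on $U$ to a fixed point in $\partial U$ at which $df$ has the eigenvalue $1$.
\end{itemize}
The same names are used for periodic components. A periodic point is \emph{parabolic} if one of its multipliers is a root of unity.

The next two theorems hold for every dissipative H\'enon map.

\begin{thm}\label{known1}
Let $U$ be an invariant Fatou component.
\begin{enumerate}
\item[(i)] {\rm(\cite{BS2})} If some orbit in $U$ has a limit point in $U$, then $U$ is an attracting or a rotation basin.
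\item[(ii)] {\rm(Snail Lemma, \cite{LP14})} If the whole sequence $f^n$ converges on $U$ to a fixed point in $\partial U$, then $U$ is a parabolic basin.
\end{enumerate}
\end{thm}

\subsection{Saddles}
Saddle periodic points exist \cite{BS3}, and they lie in $J$.

\begin{thm}\label{known2}
Let $p$ be a saddle periodic point.
\begin{enumerate}
\item[(i)] {\rm(\cite{BS2})} The closure of $W^s(p)$ is $J^+$.
\item[(ii)] {\rm(\cite[Lemma 5.1]{DL})} The boundary of $W^s(p)\cap K^-$, in the intrinsic topology of $W^s(p)\simeq\C$, is contained in $J^*$.
\end{enumerate}
\end{thm}

\section{Dominated splitting}\label{s:dom}

From now on $f$ is dissipative and has a dominated splitting over $J$. This means that there is an invariant splitting $T_J\C^2=E^s\oplus E^c$ into complex lines such that
$$
\|df^n|_{E^s_a}\|\le C\theta^n\,\|df^n|_{E^c_a}\|\qquad (a\in J,\ n\ge0)
$$
for some $C>0$ and $\theta<1$. Such a splitting is continuous. The product of the two norms is comparable to $|\Jac f|^n$, so $E^s$ is uniformly contracted. Passing to an iterate changes neither $J$ and $J^*$ nor the Fatou components and their types. We may thus assume that
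$$
\|df|_{E^s_a}\|\le\tfrac1{10}\min\big(1,\|df|_{E^c_a}\|\big)\qquad(a\in J).
$$

\subsection{Cone fields and strong stable manifolds}
Extend $E^s$ and $E^c$ to continuous transverse line fields near $J$, and decompose tangent vectors as $v=v^s+v^c$. Call $v$ \emph{horizontal} if $\|v^s\|\le\|v^c\|$. For $a\in J$ let $e_a$ be a unit vector in $E^c_a$, and let $\ell_a$ be the linear form with kernel $E^s_a$ and $\ell_a(e_a)=1$. The norms of the forms $\ell_a$ are bounded.

Let $\NN$ be the open $\delta$-neighborhood of $J$. By continuity, for small $\delta$ we have:
\begin{enumerate}
\item[(C1)] if $z,f(z)\in\NN$ and $\|v^s\|\le2\|v^c\|$ at $z$, then $df(z)v$ is horizontal;
\item[(C2)] if $a\in J$ and $\|z-a\|<2\delta$, then $e_a$ is horizontal at $z$, and $|\ell_a(v)|\ge\|v\|/3$ for every horizontal vector $v$ at $z$.
\end{enumerate}

We also use the classical Strong Stable Manifold Theorem \cite[\S5]{HPS}, in the form given by the graph transform along a forward orbit. The manifolds are complex because the transform preserves holomorphic graphs.

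\begin{thm}\label{stable}
If $\delta$ is small enough, every $a\in J$ is the center of a bidisk $\Delta_a=\{|x|,|y|<\eta\}$, in affine coordinates with $x$-axis $E^c_a$ and $y$-axis $E^s_a$, with the following property. Each $z\in\Delta_a$ whose forward orbit stays in $\NN$ lies on a holomorphic graph
$$
W(z)=\{x=\gamma_z(y),\ |y|<\eta\}
$$
such that the diameter of $f^n(W(z))$ tends to $0$. These graphs depend continuously on $z$, any two of them are equal or disjoint, and $W(a)$ is tangent to $E^s_a$.
\end{thm}

In particular $W(z)\subset K^+$. We now fix $\delta$.

\subsection{Derivatives}

\begin{lemma}\label{mult}
There is $C_0\ge1$ such that whenever $z,f(z),\dots,f^m(z)\in\NN$,
\begin{align}
\|df^m(z)\|\,\|v\|&\le C_0\,\|df^m(z)v\| &&\text{for horizontal } v,\label{hor}\\
\|df^k(z)\|\,\|df^{m-k}(f^kz)\|&\le C_0\,\|df^m(z)\| &&\text{for } 0\le k\le m.\label{almost}
\end{align}
\end{lemma}

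\begin{proof}
Let $m\ge1$, and let $e^c\in E^c_z$ and $e^s\in E^s_z$ be unit vectors. By (C1), the vectors $v_\tau=df^m(z)(e^c+\tau e^s)$ with $|\tau|\le2$ are horizontal and non-zero. So $v_\tau^c$ is an affine function of $\tau$, with values in a line, that has no zero in $\{|\tau|\le2\}$. Its norm then varies by a factor at most $3$ on $\{|\tau|\le1\}$. Hence the norms $\|v_\tau\|$, $|\tau|\le1$, are comparable to each other, and therefore to $\|df^m(z)\|$. This proves \eqref{hor}. Applying \eqref{hor} to $e^c$ and to $df^k(z)e^c$ gives \eqref{almost}, with a larger constant.
\end{proof}

The function $\log\|df^m\|$ is plurisubharmonic. Along orbits in $\NN$ the mean value inequality can be reversed, up to a constant.

\begin{lemma}\label{reverse}
There is $C_1>0$ with the following property. If $\phi:\D\to\C^2$ is holomorphic, $r<1$, and $f^j\phi(\overline\D_r)\subset\NN$ for $0\le j\le m$, then
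$$
M_r(\log\|df^m\circ\phi\|)\le\log\|df^m(\phi(0))\|+C_1 .
$$
\end{lemma}

\begin{proof}
Let $\Omega=\bigcap_{j=0}^mf^{-j}(\NN)$ and $u=\log\|df^m\|$. It suffices to find a function $h$ on $\Omega$ such that $-h$ is plurisubharmonic and $|h-u|$ is bounded independently of $m$.

Put $\Phi(z)=(z,f^mz)$. Choose a finite set $S\subset J\times J$ such that every point of $\NN\times\NN$ is within $\frac32\delta$ of $S$. For $\alpha=(a,a')\in S$ let
$$
u_\alpha(z)=\log|\ell_{a'}(df^m(z)e_a)|\quad\text{on}\quad\Omega_\alpha=\Omega\cap\{\|\Phi-\alpha\|<2\delta\}.
$$
By (C1), (C2) and \eqref{hor}, $u_\alpha$ is pluriharmonic and $|u_\alpha-u|\le C$, for a constant $C>0$ independent of $m$. The functions
$$
h_\alpha=u_\alpha+3C\delta^{-2}\big(\|\Phi-\alpha\|^2-\|\Phi\|^2\big)
$$
are also pluriharmonic on $\Omega_\alpha$. Since $\NN$ is bounded, $|h_\alpha-u|$ is bounded independently of $m$. Define $h(z)=\min\{h_\alpha(z):z\in\Omega_\alpha\}$.

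An index $\alpha$ with $\|\Phi(z)-\alpha\|\ge\frac74\delta$ never realizes this minimum. Indeed, some $\alpha'$ has $\|\Phi(z)-\alpha'\|\le\frac32\delta$, and then
$$
h_\alpha(z)-h_{\alpha'}(z)\ge-2C+3C\left(\tfrac{49}{16}-\tfrac94\right)>0 .
$$
So $h$ is locally the minimum of a fixed finite family of pluriharmonic functions.
\end{proof}

\subsection{Holomorphic disks in $K^+$}

\begin{lemma}\label{disks}
Let $\psi:\D\to K^+$ be holomorphic. Then $\psi(\D)\subset F$ or $\psi(\D)\subset J^+$. If $\psi(0)\in J$, then $\psi'(0)\in E^s$.
\end{lemma}

\begin{proof}
Suppose that $q=\psi(0)\in J^+$. For the first assertion it is enough to show that $\psi$ takes values in $J^+$ near $0$, since then $\psi^{-1}(J^+)$ is open and closed.

The forward orbit of $q$ accumulates only on $J$. After composing $\psi$ with an iterate of $f$, we may assume that this orbit lies in a compact subset of $\NN$ and that $q=(x_q,y_q)$ lies in some $\Delta_a$. If $q\in J$, no iterate is needed and we take $a=q$. By equicontinuity, $q$ has a neighborhood $W_0$ in $W(q)\cap\Delta_a$ whose forward orbit lies in a compact subset of $\NN$.

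We claim that \emph{every holomorphic germ $\phi=(x,y):(\C,0)\to K^+$ with $\phi(0)\in W_0$ takes values in $W(q)$.} Suppose not. By equicontinuity, for small $\eps$ and $|\zeta|\le\eps$ the orbit of $\phi(\zeta)$ stays in $\NN$. Write $\gamma_\zeta$ for $\gamma_{\phi(\zeta)}$, so that $\gamma_0=\gamma_q$. The holomorphic function
$$
x(\zeta)-\gamma_0(y(\zeta))=(\gamma_\zeta-\gamma_0)(y(\zeta))
$$
has an isolated zero at $0$. So for small $\eps$ it has no zero on $\partial\D_\eps$ and has positive winding number there. For $\zeta\in\partial\D_\eps$ the graphs of $\gamma_\zeta$ and $\gamma_0$ are disjoint. Moving $y(\zeta)$ linearly to $y_q$, we see that $\zeta\mapsto\gamma_\zeta(y_q)-x_q$ has the same winding number. The same is then true of $\zeta\mapsto\gamma_\zeta(y')-x'$ for all $(x',y')$ near $q$, so this continuous function vanishes somewhere in $\D_\eps$. Hence the graphs $W(\phi(\zeta))\subset K^+$ cover a neighborhood of $q$. This contradicts $q\in J^+$ and proves the claim.

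The claim shows that $W_0\subset J^+$, because through a point of $F$ there are disks in $K^+$ in all directions. It also shows that $\psi$ takes values in $W_0$ near $0$. Both assertions follow.
\end{proof}

\begin{corollary}\label{nodisk}
Every holomorphic map $\psi:\D\to J$ is constant.
\end{corollary}

\begin{proof}
By Lemma \ref{disks}, $\psi'(\zeta)\in E^s$ for all $\zeta$. The vectors $(f^{-n}\circ\psi)'(\zeta)$ are bounded, by the Cauchy estimates, while $df^{-1}$ expands $E^s$. So $\psi'=0$.
\end{proof}

The dichotomy of Lemma \ref{disks} and Corollary \ref{nodisk} extend at once to maps defined on any connected complex manifold.

\section{Periodic components}\label{s:per}

\begin{lemma}\label{periodic}
Every periodic Fatou component $U$ is an attracting, rotation or parabolic basin. The closure of the forward orbit of a compact subset of $U$ meets $J$ at most in one parabolic cycle.
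\end{lemma}

\begin{proof}
We may assume that $U$ is invariant. By Lemma \ref{disks}, a limit map $h:U\to K$ of the iterates takes all its values in $U$ or all its values in $J$.

Suppose that some orbit has a limit point in $U$. By Theorem \ref{known1}(i), $U$ is an attracting or a rotation basin, so it contains a relatively compact orbit. Then every limit map takes values in $U$, and orbits of compact sets stay away from $J$.

Otherwise every limit map $h$ takes values in $J$, and is constant by Corollary \ref{nodisk}. Its value is a fixed point, because $h\circ f=f\circ h$. In particular $\|f^{n+1}(z)-f^n(z)\|\to0$ for $z\in U$, so the limit set of the orbit of $z$ is connected. As there are finitely many fixed points, $f^n$ converges locally uniformly on $U$ to one of them, and Theorem \ref{known1}(ii) applies.
\end{proof}

\begin{lemma}\label{petals}
Let $E\subset J$ be a finite union of parabolic cycles. Then $E$ has an open neighborhood $P$ such that the points of $F$ whose orbits eventually stay in $P$ lie in finitely many Fatou components, all periodic.
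\end{lemma}

\begin{proof}
Passing to an iterate, it suffices to treat one fixed point with eigenvalues $1$ and $b$, where $|b|<1$. The fixed point is isolated. So, by Ueda and Hakim \cite{U,H}, there are local coordinates and an integer $k\ge1$ in which $f(x,y)=(x_1,y_1)$ is given by
$$
x_1=x-x^{k+1}+O(|x|^{k+2}),\qquad y_1=by+O(|x|+|y|^2).
$$
For $\xi=1/(kx^k)$ we get $\xi_1=\xi+1+O(|x|)$. Take a bidisk $P=\{|x|,|y|<\eta\}$ on which $\re\xi_1\ge\re\xi+\frac12$ and $|y_1|\le\frac{1+|b|}2|y|+C|x|$. For large $R$ the open set
$$
\Pi=\{\re\xi>R,\ |y|<\eta\}\subset P
$$
is forward invariant, so it lies in $F$. It has $k$ components. Hence it meets finitely many Fatou components, and these are periodic. The disk $P\cap\{x=0\}$ is also forward invariant, so it lies in $J^+$ by Lemma \ref{disks}. An orbit in $F$ that stays in $P$ therefore avoids $\{x=0\}$, and must enter $\Pi$.
\end{proof}

\section{Size of pullbacks: proof for H\'enon maps}\label{s:key}

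We first make some choices, listed in the order in which they depend on each other.

\smallskip\noindent\emph{The set $Q$.} As $\eps_0\to0$, the compact sets
$$
Q=\{G^+\le\eps_0,\ G^-\le\eps_0\}\sm\NN
$$
decrease to $K\sm\NN\subset F$. Fix $\eps_0>0$ for which $Q\subset F$. Then $Q$ meets finitely many Fatou components. Let $\nu$ be the number of wandering ones among them, and let $Q_{\rm per}$ be the part of $Q$ in the periodic ones.

\smallskip\noindent\emph{The set $E$.} Let $\PP$ be the closure of the forward orbit of $Q_{\rm per}$. By Lemma \ref{periodic}, $E=\PP\cap J$ is a finite union of parabolic cycles.

\smallskip\noindent\emph{The lines.} Let $q\in J\sm E$. Choose a unit vector $e=(e_1,e_2)\notin E^s_q$ with $|e_2|<|e_1|$. The set of points $z+te$ with $\|z-q\|\le1$, $t\in\C$ and $G^+(z+te)\le\eps_0$ is bounded. So it lies in a compact set
$$
X=\{G^+\le\eps_0,\ G^-\le R\}.
$$
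Choose an integer $n_0\ge0$ with $Rd^{-n_0}\le\eps_0$.

\smallskip
The point of the next lemma is that the number of exceptional moments does not depend on $r$.

\begin{lemma}\label{moments}
For every $r<1$ there is a ball $B=B(q,\beta)\subset\{G^+\le\eps_0\}\sm\PP$, with $\beta\le1$, that has the following property. Let $z\in B$, $n\ge1$, and let $\phi:\D\to(z+\C e)\cap f^{-n}(B)$ be holomorphic. Then $f^j\phi(\D)\subset X$ for $0\le j\le n$, and $f^j\phi(\overline\D_r)\subset\NN$ for all but at most $n_0+\nu$ of these $j$.
\end{lemma}

\begin{proof}
There is $\eps\in(0,\eps_0]$ such that for every holomorphic $\chi:\D\to X\cap\{G^+\le\eps\}$,
\begin{equation}\label{trap}
\chi(\overline\D_r)\cap Q\ne\emptyset\quad\Longrightarrow\quad\chi(\overline\D_r)\subset F .
\end{equation}
Otherwise Montel's Theorem would give a limit disk in $K^+$ meeting both $Q\subset F$ and the closed set $\C^2\sm F$, contrary to Lemma \ref{disks}.

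Choose $B$ inside $\{G^+\le\eps\}\sm\PP$. For $0\le j\le n$ we then have $G^+\le\eps$ and $G^-\le Rd^{-j}$ on $f^j\phi(\D)$, so this set lies in $X$. Suppose that $j\ge n_0$ and that $f^j\phi(\overline\D_r)$ is not contained in $\NN$. Then it meets $Q$. It does not meet $Q_{\rm per}$, since $B\cap\PP=\emptyset$. By \eqref{trap} it lies in one of the $\nu$ wandering components that meet $Q$. A wandering component can occur for only one value of $j$.
\end{proof}

\begin{prop}\label{key}
Let $q\in J\sm E$ and let $e$ be as above. There exist a ball $B=B(q,\beta)\subset\{G^+\le\eps_0\}\sm\PP$ and a constant $\kappa>0$ with the following property. If $z\in B$, $f^n(z)\in B(q,\beta/2)$, and $z,f(z),\dots,f^n(z)\in\NN$, then
$$
f^n(z+te)\in B\qquad\text{for}\quad|t|<\kappa/\|df^n(z)\| .
$$
\end{prop}

\begin{proof}
Put
$$
N=3(n_0+\nu)+2,\qquad C_2=\max_X\big|\log\|df\|\big|,\qquad A=N(\log C_0+C_1+2C_2).
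$$
Let $r$ and $c$ be given by Proposition \ref{schwarz} for this $A$, and let $B$ be given by Lemma \ref{moments} for this $r$. None of these depends on $z$ or $n$. We may assume that $n\ge1$.

For a set of integers $T=\{0=t_0<t_1<\dots<t_k=n\}$ define, for $w\in\C^2$,
$$
\la_T(w)=\prod_{i=1}^k\big\|df^{\,t_i-t_{i-1}}(f^{t_{i-1}}w)\big\|,\qquad\la(w)=\max_{\#T\le N}\la_T(w).
$$
The function $\la$ is continuous, $\la\ge\|df^n\|>0$, and $\log\la$ is plurisubharmonic.

Call $T$ \emph{adapted} to $w$ if, for each $i$ with $t_i-t_{i-1}>1$, we have $f^j(w)\in\NN$ for $t_{i-1}\le j\le t_i$. Adding a point to any set $T$ does not decrease $\la_T$. Adding a point to an adapted set keeps it adapted and, by \eqref{almost}, multiplies $\la_T(w)$ by at most $C_0$. So if $T$ is adapted to $w$ and $\#T'\le N$, then $\la_{T'}(w)\le\la_{T\cup T'}(w)\le C_0^N\la_T(w)$. Thus
\begin{equation}\label{adapted}
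\la(w)\le C_0^N\la_T(w)\qquad\text{whenever $T$ is adapted to $w$.}
\end{equation}

We apply Proposition \ref{schwarz} to $g(t)=f^n(z+te)$, to the function $t\mapsto\la(z+te)$, and to the component $V$ of $g^{-1}(B)$ containing $0$. This component is bounded, because $G^+(z+te)\le\eps_0$ on it. Condition (a) is clear.

To check (b), let $\psi:\D\to V$ be holomorphic and put $\phi=z+\psi e$. Let $T$ consist of $0$, $n$, the exceptional moments $j$ of Lemma \ref{moments}, and their neighbors $j\pm1$ in $[0,n]$. Then $\#T\le N$, and $T$ is adapted to every point of $\phi(\overline\D_r)$. For each factor of $\la_T\circ\phi$, the mean of its logarithm over $\partial\D_r$ exceeds the value at $0$ by a bounded amount. The excess is at most $C_1$ if $t_i-t_{i-1}>1$, by Lemma \ref{reverse}, and at most $2C_2$ if $t_i-t_{i-1}=1$. Together with \eqref{adapted} this gives
\begin{align*}
M_r(\log\la\circ\phi)&\le N\log C_0+M_r(\log\la_T\circ\phi)\\
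&\le A+\log\la_T(\phi(0))\le A+\log\la(\phi(0)),
\end{align*}
which is (b).

Hence $V$ contains the disk $\{|t|<c\beta/\la(z)\}$. Finally, $\{0,n\}$ is adapted to $z$, so $\la(z)\le C_0^N\|df^n(z)\|$ by \eqref{adapted}. We can take $\kappa=c\beta C_0^{-N}$.
\end{proof}

\section{Consequences}\label{s:cons}

\begin{prop}\label{avoid}
Every $q\in J\sm E$ has an open neighborhood that each forward orbit in $F$ visits only finitely often.
\end{prop}

\begin{proof}
Let $B$, $e$ and $\kappa$ be as in Proposition \ref{key}. Let $B'\subset B(q,\beta/2)$ be a neighborhood of $q$, and suppose that the orbit of some $z\in F$ lies in $B'$ at moments $n_1<n_2<\cdots$. Since $B\cap\PP=\emptyset$, this orbit avoids $Q_{\rm per}$, so it meets $Q$ at most $\nu$ times. Moreover $G^+=0$ and $G^-\to0$ along it. After discarding an initial segment we may therefore assume that the orbit stays in $\NN$.

As $z\in F$, the positive numbers $a_k=\|df^{n_k}(z)\|$ are bounded. Choose $j$ with $\liminf_k a_k<2a_j$, and put $z'=f^{n_j}(z)\in B'$. By \eqref{almost},
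$$
\|df^{\,n_k-n_j}(z')\|\le C_0\,a_k/a_j<2C_0
$$
for infinitely many $k$. By Proposition \ref{key}, infinitely many iterates map the disk $\{z'+te:|t|<\kappa/(2C_0)\}$ into $B$. So this disk lies in $K^+$.

The radius of the disk does not depend on $B'$. If the above happened for arbitrarily small $B'$, the closed set $K^+$ would contain $\{q+te:|t|<\kappa/(2C_0)\}$. Since $e\notin E^s_q$, this contradicts Lemma \ref{disks}.
\end{proof}

Let $O\supset J\sm E$ be the union of these neighborhoods. No forward orbit in $F$ has a limit point in $O$.

\begin{corollary}\label{finite}
There are finitely many Fatou components, and all of them are periodic.
\end{corollary}

\begin{proof}
Let $P$ be the neighborhood of $E$ from Lemma \ref{petals}. The set $Q'=K\sm(O\cup P)$ is a compact subset of $F$, so it meets finitely many components. Let $z\in F$. The limit points of its forward orbit lie in $K\sm O\subset P\cup Q'$. If they all lie in $P$, then $z$ belongs to one of the finitely many periodic components of Lemma \ref{petals}. Otherwise the orbit enters some component meeting $Q'$ infinitely often. That component is periodic, and $z$ belongs to its cycle.
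\end{proof}

\begin{corollary}\label{norot}
There are no rotation basins.
\end{corollary}

\begin{proof}
Let $U$ be a rotation basin with invariant Riemann surface $\Sigma$. The points of $\Sigma$ are recurrent and lie in $K$, so $\overline\Sigma\subset K\sm O$. The non-empty set $\overline\Sigma\sm\Sigma$ lies in $K\cap\partial U\subset J$, hence in the finite set $E$. A polynomial that vanishes on $E$, but not identically on $\Sigma$, now violates the Maximum Principle on $\Sigma$.
\end{proof}

\begin{prop}\label{JJ}
$J=J^*$.
\end{prop}

\begin{proof}
Let $a\in J$ and let $p$ be a saddle. By Theorem \ref{known2}(i) there are points $z_k\in W^s(p)\subset J^+$ converging to $a$. The compact sets $J^+\cap\{G^-\le\eps\}$ are forward invariant and decrease to $J$ as $\eps\to0$. Since $G^-(z_k)\to0$, the forward orbit of $z_k$ stays in $\NN$ for large $k$. So the graphs $W(z_k)$ are defined, lie in $W^s(p)$, and converge to $W(a)$.

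Let $D\subset W(a)$ and $D_k\subset W(z_k)$ be the parts of these graphs over a small disk centered at $y=0$. By Lemma \ref{disks} we have $D\subset J^+$, so $D\not\subset K^-$ by Corollary \ref{nodisk}. Thus $G^-|_D$ is non-constant and has a minimum at $a$, so it is not harmonic. Then $G^-|_{D_k}$ is not harmonic for large $k$, which forces $D_k$ to meet both $K^-$ and its complement. By Theorem \ref{known2}(ii), $D_k$ meets $J^*$. Since $D$ is arbitrarily small, $a\in J^*$.
\end{proof}

Corollary \ref{finite}, Lemma \ref{periodic}, Corollary \ref{norot} and Proposition \ref{JJ} together prove Theorem \ref{main}. \qed

\medskip
The main estimate also gives hyperbolicity away from the parabolic cycles.

\begin{corollary}
A compact invariant set $\Lambda\subset J$ without parabolic points is hyperbolic. In particular, $f$ is hyperbolic if it has no parabolic cycle.
\end{corollary}

\begin{proof}
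For $q\in\Lambda$ take $B$, $e$ and $\kappa$ from Proposition \ref{key}. Let $B_q\subset B(q,\beta/2)$ be a closed ball around $q$ such that $e\notin E^s_z$ for all $z\in J\cap B_q$. Then $\|df^n(z)\|\to\infty$ as $n\to\infty$, uniformly over the points $z\in\Lambda\cap B_q$ with $f^n(z)\in B_q$. Otherwise Proposition \ref{key} would give, in the limit, a disk in $K^+$ through a point of $J\cap B_q$ in the direction $e$, contrary to Lemma \ref{disks}.

Cover $\Lambda$ by $m$ of the balls $B_q$. An orbit segment in $\Lambda$ splits into at most $m$ pieces that begin and end in the same ball, and at most $m$ single steps: go to the last visit to the current ball, take one step, and repeat. By \eqref{almost}, $\|df^n\|\to\infty$ uniformly on $\Lambda$. By \eqref{hor}, $E^c$ is uniformly expanded over $\Lambda$.
\end{proof}

\end{document}
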